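\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\CC{\mathcal C}
\def\MM{\mathcal M}
\def\NN{\mathcal N}
\def\OO{\mathcal O}
\def\RR{\mathcal R}
\def\GL{\mathrm{GL}}
\def\Prob{\mathrm{Prob}}
\def\lto{\rightsquigarrow}

\begin{document}
\title{Uniform exactness and the rates of cogrowth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finitely generated linear group, a hyperbolic group, or a mapping class group. We show that $\Gamma$ is uniformly exact: for each $k$, the Cayley graphs defined by all $k$-tuples in $\Gamma$ have property A with the same constants. This also holds for the class of all discrete subgroups of $\GL_d(\C)$, and for the class of all closed orientable $3$-manifold groups (Theorems \ref{main} and \ref{main.hyp}).

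Hence, whenever marked subgroups of these groups converge, their regular representations converge strongly, and their cogrowth rates converge (Theorem \ref{cont}). In the equationally Noetherian cases, which include lattices of any rank, the spectral gaps of $k$-tuples form a well-ordered set (Theorem \ref{well}).
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Definitions and results}

Let $G$ be a group generated by a tuple $S=(s_1,\dots,s_k)$. We call $(G,S)$ a {\it $k$-marked group} and regard it as a quotient $F_k/N$ of the free group. Its ball of radius $R$ is denoted by $B_R(S)$. An element $f\in\C[F_k]$ acts on $\ell^2(G)$ by an operator $\lambda_G(f)$, through the left regular representation. The {\it spectral radius} and the {\it isoperimetric constant} are
$$\rho(G,S)=\frac1{2k}\Big\|\sum_i\lambda_G(s_i+s_i^{-1})\Big\|,\qquad
h(G,S)=\inf_A\frac1{|A|}\sum_i|s_iA\,\triangle\, A|,$$
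where $A$ runs over the non-empty finite subsets of $G$.

If $k\ge2$ and $N\ne1$, the exponential growth rate $\alpha$ of $N$ inside $F_k$ is the {\it cogrowth rate} of $(G,S)$. By Grigorchuk's formula \cite{Gr}, $\alpha\ge\sqrt{2k-1}$ and $2k\rho=\alpha+(2k-1)/\alpha$. So statements about $\rho$ are statements about the rate of growth of the relations.

Fujiwara and Sela \cite{FS} proved that the growth rates of a non-elementary hyperbolic group form a well-ordered set. Fujiwara \cite{F} extended this to equationally Noetherian groups that act acylindrically and have short hyperbolic elements, for example rank-1 lattices. Both proofs rest on a continuity theorem: when marked groups converge to a limit group, their growth rates converge.

We prove that a much finer invariant is continuous, namely the norm of every element of the group ring. No acylindricity and no short hyperbolic elements are needed, and lattices of any rank are covered. The method of \cite{FS,F} does not apply here. It bounds growth from below using a well-chosen family of words, whereas an upper bound for cogrowth has to account for all words.

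The main result concerns uniform exactness, which is explained in Definition \ref{def.ue}.

\begin{thm}[Uniform exactness for linear groups]\label{main}
\ \begin{enumerate}
\item Every finitely generated linear group, over any field, is uniformly exact.
\item For each $d$, the class of all discrete subgroups of $\GL_d(\C)$ is uniformly exact.
\end{enumerate}
\end{thm}

The same method treats the other families considered in \cite{F}.

\begin{thm}[Section \ref{section.ex}]\label{main.hyp}
The following are uniformly exact.
\begin{enumerate}
\item Every hyperbolic group, and more generally every group that is hyperbolic relative to finitely many finitely generated, uniformly exact subgroups.
\item The mapping class group of a closed orientable surface with finitely many punctures.
\item The class of fundamental groups of all closed orientable $3$-manifolds.
\end{enumerate}
\end{thm}

We turn to applications. For a class of groups $\CC$, let $\MM_k(\CC)$ be the set of isomorphism classes of marked groups $(\langle S\rangle,S)$, where $\Gamma\in\CC$ and $S\in\Gamma^k$. A single group is treated as a class with one member.

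\begin{thm}[Strong convergence]\label{cont}
Let $\CC$ be uniformly exact. If $(G_n,S_n)\in\MM_k(\CC)$ converges to a marked group $(L,S)$, then
$$\lim_{n\to\infty}\|\lambda_{G_n}(f)\|=\|\lambda_L(f)\|\qquad\text{for every } f\in\C[F_k].$$
In particular $\rho(G_n,S_n)\to\rho(L,S)$. Also $h(G_n,S_n)\to h(L,S)$.
\end{thm}

The case $L=F_k$ gives the following. For all $d,k$ and $\epsilon>0$ there is $g$ such that any $k$ matrices that generate a discrete subgroup of $\GL_d(\C)$, and satisfy no relation shorter than $g$, have
$$\rho\le\frac{\sqrt{2k-1}}k+\epsilon .$$
This is within $\epsilon$ of the least possible value \cite{Ke}. For another example, the theorem applies to the hyperbolic Dehn fillings of a cusped $3$-manifold.

\begin{thm}[Well-orderedness]\label{well}
Let $\CC$ be uniformly exact and equationally Noetherian, and fix $k$.
\begin{enumerate}
\item The sets of values of $1-\rho$ and of $h$ on $\MM_k(\CC)$ are well-ordered.
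\item For each $t$ there are finitely many $k$-marked groups such that a member of $\MM_k(\CC)$ has $\rho\ge t$ if and only if it is a marked quotient of one of them.
\end{enumerate}
\end{thm}

Thus a linear or hyperbolic group that has a generating $k$-tuple has one of largest spectral radius, and one of smallest isoperimetric constant. It is necessary to fix $k$, since adding many elements of one cyclic subgroup drives $\rho$ to $1$.

\begin{thm}[Finiteness]\label{finite}
Let $\CC$ be as in Theorem \ref{well}. For all $k,c$ and $t$, only finitely many $(G,S)\in\MM_k(\CC)$ have $\rho(G,S)=t$ and no amenable normal subgroup of order greater than $c$.
\end{thm}

\subsection{Uniform exactness}

Let $S\in\Gamma^k$. An {\it $(R,\epsilon)$-map} for $S$ is a map $\zeta:\Gamma\to\Prob(B_R(S))$ such that
$$\|s_i\zeta(x)-\zeta(s_ix)\|_1\le\epsilon\qquad\text{for all } x\in\Gamma \text{ and all } i.$$
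Since $\Gamma$ is a disjoint union of cosets of $\langle S\rangle$, the existence of such a map depends only on the marked group $(\langle S\rangle,S)$. The group $\langle S\rangle$ is {\it exact}, or has {\it property A}, if for each $\epsilon>0$ there is an $(R,\epsilon)$-map for some $R$. Exactness passes to subgroups; see \cite[Chapter 5]{BO}.

\begin{definition}[Uniformly exact]\label{def.ue}
A class $\CC$ is {\it uniformly exact} if for all $k$ and $\epsilon>0$ there is $R$ such that every member of $\MM_k(\CC)$ has an $(R,\epsilon)$-map.
\end{definition}

The closest earlier work is by Ozawa \cite{Oz3}. He introduced uniform exactness, observed that it implies strong convergence, and proved it for a class containing free groups and their limit groups. We have phrased the definition in the form we need, and we include a proof of the implication. What is new in Theorem \ref{cont} is the range of groups to which it applies. Strong convergence along specially constructed sequences was proved in \cite{LM,AGKP,Oz2,V}.

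Exactness itself is known for linear groups \cite{GHW}, hyperbolic groups \cite{A}, groups hyperbolic relative to exact groups \cite{Oz1}, and mapping class groups \cite{Ki,H}. Our proof of Theorem \ref{main} does not use \cite{GHW}, but it borrows the use of valuations and triangular coordinates from \cite{GHW,GTY}.

Breuillard and Gelander \cite{BG}, and Breuillard \cite{Br} uniformly over all fields, showed that $1-\rho$ is bounded away from $0$ on the $k$-tuples generating non-amenable subgroups of $\GL_d$. For the classes in Theorem \ref{main}, Theorem \ref{well} gives a gap above every value, not only above $0$. We do not obtain Breuillard's uniformity over all fields; see Question \ref{q.all}.

\subsection{Limit groups and equational Noetherianity}

A sequence $(G_n,S_n)$ {\it converges} to $(L,S)$ if each $w\in F_k$ is eventually trivial in $G_n$ when it is trivial in $L$, and eventually non-trivial otherwise. We call $L$ the {\it limit group}. The space of $k$-marked groups is compact and metrizable.

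\begin{definition}[Equationally Noetherian]
A class $\CC$ is {\it equationally Noetherian} if for all $k$, every $W\subset F_k$ has a finite subset $W_0$ such that each homomorphism $F_k\to\Gamma\in\CC$ that kills $W_0$ also kills $W$.
\end{definition}

By Hilbert's basis theorem, this holds for the class of subgroups of $\GL_d$ over a field. It holds for hyperbolic groups \cite{RW}, for groups hyperbolic relative to equationally Noetherian groups \cite{GrH}, and for the class of compact $3$-manifold groups \cite{GHL}. We do not address it for mapping class groups, for which Theorems \ref{well} and \ref{finite} are therefore conditional.

Taking $W$ to be the set of relations of $L$ gives the following standard fact.

\begin{lemma}\label{basic}
Let $\CC$ be equationally Noetherian. Every $k$-marked group $(L,S)$ has a neighborhood in which all members of $\MM_k(\CC)$ are marked quotients of $(L,S)$.
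\end{lemma}

\begin{example}\label{non.ex}
The free group $F_2$ has $\rho=\sqrt3/2$ and is a limit of finite groups, which have $\rho=1$. So a group containing all finite groups is not uniformly exact. Such a group can be finitely generated and amenable, hence exact: take the permutations of $\Z$ that agree with a translation outside a finite set.

Similarly $\GL_2(\overline{\mathbb F}_p)$ is not uniformly exact, as one sees by reducing a free subgroup of $\GL_2(\mathbb F_p[t])$ modulo irreducible polynomials. So finite generation cannot be dropped from Theorem \ref{main}(1).
\end{example}

\section{Limit groups acting on ultraproducts}

We restate uniform exactness as the amenability of one action of the limit group. The advantage is that this action can then be studied one subgroup at a time.

Every countable set is given an enumeration, to which the word ``first'' refers. This makes our choices measurable.

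\subsection{Almost equivariant kernels}

Let $L$ be a countable group. An {\it $L$-space} is a measurable space on which $L$ acts measurably. A {\it kernel} from $Y$ to $Z$ assigns to each $y\in Y$, measurably, a probability measure $\zeta(y)$ on $Z$. The total variation norm is normalized to be the $\ell^1$-norm on countable sets.

\begin{definition}
For $L$-spaces $Y,Z$ we write $Y\lto Z$ if the following holds. For every probability measure $m$ on $Y$, finite set $E\subset L$ and $\epsilon>0$, there are a kernel $\zeta$ from $Y$ to $Z$ and a measurable function $D$ on $Y$ such that $\int D\,dm<\epsilon$ and
$$\|g\zeta(y)-\zeta(gy)\|\le D(y)\qquad(g\in E,\ y\in Y).$$
\end{definition}

\begin{lemma}\label{tools}
\ \begin{enumerate}
\item The relation $\lto$ is transitive.
\item Let $Z$ be standard Borel and let $\phi_j:Y\to Z$ be measurable maps. Suppose that for all $g$ and $y$ we have $\phi_j(gy)=g\phi_j(y)$ for all large $j$. Then $Y\lto Z$.
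\item Let $A$ be a second countable, locally compact, amenable group acting measurably on $Z$ and commuting with $L$. Suppose there are measurable maps $\phi:Y\to Z$ and $a_g:Y\to A$ with $g\phi(y)=a_g(y)\phi(gy)$ for all $g$ and $y$. Then $Y\lto Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $(\zeta,D)$ for $m$, and then $(\eta,D')$ for the measure $\int\zeta(y)\,dm(y)$. The defect of the composite kernel at $y$ is at most $D(y)+\int D'\,d\zeta(y)$. This has integral less than $2\epsilon$.

(2) The measure of the set where $\phi_j(gy)\ne g\phi_j(y)$ tends to $0$. Take the Dirac mass at $\phi_j(y)$ for large $j$.

(3) Choose a compact $C\subset A$ that contains $a_g(y)$ for all $g\in E$ and all $y$ outside a set of measure $\epsilon$. By Reiter's condition there is a probability measure $\nu$ on $A$ with $\|\nu a-\nu\|<\epsilon$ for $a\in C$. Let $\zeta(y)$ be the image of $\nu$ under $a\mapsto a\phi(y)$. Then $g\zeta(y)$ and $\zeta(gy)$ are the images of $\nu a_g(y)$ and of $\nu$ under the same map. So the defect is less than $\epsilon$ outside a set of measure $\epsilon$.
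\end{proof}

If $A$ is countable and $Z$ is standard Borel, it suffices in (3) to check that $g\phi(y)\in A\phi(gy)$, since we may take the first suitable $a_g(y)$.

\subsection{Tame groups}

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. ``Almost every $n$'' refers to $\omega$. Given groups $\Gamma_n$, let $\Omega=\prod_\omega\Gamma_n$. We equip $\Omega$ with the $\sigma$-algebra generated by the {\it internal} sets $\prod_\omega A_n$. Every function $x\mapsto\lim_\omega f_n(x_n)$ is then measurable. If $m_n$ are probability measures on $\Gamma_n$, then $\prod_\omega A_n\mapsto\lim_\omega m_n(A_n)$ extends to a probability measure on $\Omega$, the Loeb measure \cite{Lo}.

Let $L<\Omega$ be generated by a finite tuple $S$. We represent $S$ by tuples $S_n$ in $\Gamma_n$ and put $L_n=\langle S_n\rangle$. Then $(L,S)$ is the $\omega$-limit of $(L_n,S_n)$. In particular, for each $R$ the balls $B_R(S)$ and $B_R(S_n)$ are identified for almost every $n$. If $H<L$ is finitely generated, then $H_n<L_n$ for almost every $n$.

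\begin{definition}
The group $L$ is {\it tame} if $\Omega\lto L$, where $L$ acts on both spaces by left multiplication.
\end{definition}

\begin{lemma}[Criterion]\label{criterion}
The group $L$ is tame if and only if for each $\epsilon>0$ there is $R$ such that almost every $S_n$ has an $(R,\epsilon)$-map.

Consequently, a class $\CC$ is uniformly exact if and only if all finitely generated subgroups of all ultraproducts of members of $\CC$ are tame.
\end{lemma}

\begin{proof}
If $\zeta_n$ are $(R,\epsilon)$-maps, then $\zeta(x)=\lim_\omega\zeta_n(x_n)$ is a kernel from $\Omega$ to $L$. Its defect on words of length $l$ is at most $l\epsilon$. This proves one direction.

Conversely, suppose the condition fails for $\epsilon$. Then there are $R_n$ with $\lim_\omega R_n=\infty$ such that almost no $S_n$ has an $(R_n,\epsilon)$-map. Put
$$D_\zeta(x)=\sum_i\|s_i\zeta(x)-\zeta(s_ix)\|_1.$$
The maps $\zeta:\Gamma_n\to\Prob(B_{R_n}(S_n))$ form a compact convex set, on which each $D_\zeta(x)$ is continuous and convex. By compactness there is a finite subset of $\Gamma_n$ on which $\max_xD_\zeta(x)>\epsilon$ for all $\zeta$. By the minimax theorem there is a probability measure $m_n$ with $\int D_\zeta\,dm_n\ge\epsilon$ for all $\zeta$. Let $m$ be the Loeb measure.

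If $L$ is tame, there is $\zeta:\Omega\to\Prob(L)$ with $\int D_\zeta\,dm<\epsilon$. Internal sets are dense in the measure algebra of $m+\sum_i(s_i)_*m$. So we may assume that $\zeta$ is constant on the pieces of a finite internal partition, and that its values are supported in one ball $B_R(S)$. It then comes from maps $\zeta_n:\Gamma_n\to\Prob(B_R(S_n))$, and
$$\lim_\omega\int D_{\zeta_n}\,dm_n=\int D_\zeta\,dm<\epsilon.$$
This is a contradiction, since $R\le R_n$ for almost every $n$.

Finally, $\CC$ fails to be uniformly exact exactly when, for some $k$ and $\epsilon$, there are $k$-tuples $S_n$ with no $(n,\epsilon)$-map. The last assertion follows.
\end{proof}

Thus tameness depends only on the marked groups $(L_n,S_n)$. We are free to conjugate them, or to change the ambient groups $\Gamma_n$. The next lemma is a version of \cite[Proposition 11]{Oz1}.

\begin{lemma}[Passing to stabilizers]\label{stab}
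Let $Q$ be a countable $L$-set with $\Omega\lto Q$. If every finitely generated subgroup of $L$ that fixes a point of $Q$ is tame, then $L$ is tame.
\end{lemma}

\begin{proof}
The kernels $x\mapsto\delta_x\otimes\zeta(x)$ show that $\Omega\lto\Omega\times Q$. So it suffices to prove $\Omega\times Q\lto L$. Given $m,E,\epsilon$, choose a finite $Q_0\subset Q$ with $m(\Omega\times Q_0)>1-\epsilon$. Choose orbit representatives, and write $q=\sigma(q)\bar q$, where $\sigma(q)\in L$ and $\bar q$ is the representative. The element $c(g,q)=\sigma(gq)^{-1}g\sigma(q)$ fixes $\bar q$.

For a representative $r$, let $E_r$ be the finite set of all $c(g,q)$ with $g\in E$, $q\in Q_0$ and $\bar q=r$. Let $m_r$ be the image of $m|_{\Omega\times Lr}$ under $(x,q)\mapsto\sigma(q)^{-1}x$. Since $\langle E_r\rangle$ is tame, there are maps $\zeta_r:\Omega\to\Prob(L)$ whose defects $D_r$ on $E_r$ satisfy $\sum_r\int D_r\,dm_r<\epsilon$. Put
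$$\zeta(x,q)=\sigma(q)\,\zeta_{\bar q}(\sigma(q)^{-1}x).$$
With $y=\sigma(q)^{-1}x$ and $c=c(g,q)$ we have
$$\|g\zeta(x,q)-\zeta(gx,gq)\|=\|c\,\zeta_{\bar q}(y)-\zeta_{\bar q}(cy)\|.$$
This is at most $D_{\bar q}(y)$ if $q\in Q_0$, and at most $2$ otherwise. So the defect has integral less than $3\epsilon$.
\end{proof}

\begin{lemma}\label{easy}
The group $L$ is tame in each of the following cases.
\begin{enumerate}
\item $L$ is amenable.
\item There are homomorphisms $\pi_n:L_n\to\Gamma_n'$ such that the induced map $\pi:L\to\prod_\omega\Gamma_n'$ has tame image and amenable kernel.
\item Almost every $S_n$ is conjugate into a fixed finite subset of a fixed exact group.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use constant kernels. For (2), take $\Gamma_n=L_n$. Then $\Omega\lto\prod_\omega\Gamma'_n\lto\pi(L)$, and Lemma \ref{stab} applies by (1). In (3) the marked group $(L_n,S_n)$ is the same for almost every $n$, and Lemma \ref{criterion} applies.
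\end{proof}

\section{Linear groups}

\subsection{The key proposition}

Let $\Bbbk$ be either $\C$ or a field with an ultrametric absolute value. Let $\Omega=\prod_\omega\GL_d(\Bbbk)$. For $g\in\GL_d(\Bbbk)$ put
$$\ell(g)=\log\max_{i,j}\{1,\ |g_{ij}|,\ |(g^{-1})_{ij}|\}.$$
The {\it scale} of a finite tuple $S$ in $\Omega$ is the sequence $\mu_n=\max_{s\in S_n}\ell(s)$. For $\Bbbk=\C$ we call it {\it negligible} if $\lim_\omega\mu_n<\infty$. In the ultrametric case we call it negligible if $\mu_n=0$ for almost every $n$. A subgroup of $\Omega$ is {\it bounded} if one of its conjugates is generated by a tuple of negligible scale.

\begin{prop}\label{key}
Let $L<\Omega$ be finitely generated. If every bounded finitely generated subgroup of $L$ is tame, then $L$ is tame.
\end{prop}

The proof occupies Section \ref{section.key}. We first deduce Theorem \ref{main}.

Let $B$ be the upper triangular group. Let $U$ be the unitary group if $\Bbbk=\C$, and $\GL_d$ of the valuation ring otherwise. Then $\GL_d(\Bbbk)=UB$. For each $x$ we fix $\kappa(x)\in U$ with $x\in\kappa(x)B$. On $\Omega$ we apply $\kappa$ coordinatewise.

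\subsection{Discrete subgroups}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose each $L_n<\GL_d(\C)$ is discrete. We must show that $L$ is tame. By Proposition \ref{key} we may assume, after conjugating, that the scale of $S$ is negligible. Then $\theta(g)=\lim_\omega g_n$ is a homomorphism $L\to\GL_d(\C)$. Let $H$ be the closure of its image, $H^0$ the identity component of $H$, and $L^0=\theta^{-1}(H^0)$.

We claim that $L^0$ is nilpotent. By the Zassenhaus lemma \cite[Theorem 8.16]{Ra}, there is an open neighborhood $O$ of $1$ in $\GL_d(\C)$ whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. Such a subgroup has class at most $2d^2$. As $H^0$ is open in $H$, the group $\theta(L^0)$ is dense in the connected group $H^0$. It is therefore generated by its intersection with $O$, and so $L^0$ is generated by $L^0\cap\theta^{-1}(O)$. Any finitely many elements of this set have their $n$-th coordinates in $L_n\cap O$ for almost every $n$. The claim follows.

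Let $L$ act on $\GL_d(\C)$ by left multiplication through $\theta$, and put $\phi(x)=\lim_\omega\kappa(x_n)$. Then $\theta(g)\phi(x)\in\phi(gx)B$. Since $B$ is amenable, Lemma \ref{tools}(3) gives $\Omega\lto\GL_d(\C)$. A Borel transversal for $H$ gives an $H$-equivariant Borel map $\GL_d(\C)\to H\to H/H^0$. Thus $\Omega\lto H/H^0$. This set is countable and its stabilizers in $L$ equal $L^0$. So $L$ is tame by Lemmas \ref{stab} and \ref{easy}(1).
\end{proof}

\subsection{Finitely generated linear groups}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We show that $\GL_d(\RR)$ is uniformly exact for every $d$ and every finitely generated domain $\RR$. We use induction on the transcendence degree $e$ of its fraction field $F$ over the prime field. Let $L<\prod_\omega\GL_d(\RR)$ be finitely generated.

Given finitely many discrete valuations of $F$, we can apply Proposition \ref{key} to each in turn. In proving that $L$ is tame we may therefore assume:
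\begin{itemize}
\item[$(*)$] for each of these valuations, almost every $L_n$ is conjugate in $\GL_d(F)$ into $\GL_d$ of the valuation ring.
\end{itemize}

Suppose $e=0$. In positive characteristic $\RR$ is finite. In characteristic zero, restriction of scalars reduces us to $\RR=\Z[1/N]$, with a larger $d$. Use $(*)$ for the primes dividing $N$. For almost every $n$, the elements of $L_n$ then have a common denominator, so $L_n$ is discrete in $\GL_d(\C)$. Part (2) shows that $L$ is tame.

Suppose $e\ge1$. Choose a subfield $F_0$ of transcendence degree $e-1$ that is algebraically closed in $F$. Then $F/F_0$ is a function field of one variable. Use $(*)$ for the finitely many places at which a generator of $\RR$ has a pole. The coefficients of the characteristic polynomial of any element of $L_n$ now have no poles, so they lie in $F_0$.

Let $\pi:F_0[\RR]\to F_1$ be the quotient by a maximal ideal. The field $F_1$ is finite over $F_0$, so $\GL_d(\pi(\RR))$ is uniformly exact by induction. Since $\pi$ is the identity on $F_0$, each $g\in L_n$ with $\pi(g)=1$ is unipotent. By Kolchin's theorem the kernel of $\pi$ on $L_n$ is nilpotent of class at most $d$, and so is the kernel on $L$. Lemma \ref{easy}(2) shows that $L$ is tame.
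\end{proof}

\begin{question}\label{q.all}
Is $\GL_d(\C)$, as an abstract group, uniformly exact? Is $\GL_d(\mathbb Q)$?
\end{question}

Our argument does not decide this, because it treats only finitely many absolute values.

\section{Reduction to bounded subgroups}\label{section.key}

We prove Proposition \ref{key}. The idea is as follows. After rescaling the absolute value, $L$ acts on a vector space over a countable valued field, and hence on its space of norms. This space plays the role of the limit tree in \cite{FS}. A point of $\Omega$ gives a random norm, almost equivariantly. There are uncountably many norms and the orbits are usually not discrete, so Lemma \ref{stab} does not apply yet. We move the norm into a fixed countable orbit in two steps, keeping almost equivariance. The stabilizers of points of this orbit have an infinitely smaller scale, and the scale can drop only finitely many times.

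\subsection{Rescaling}

Let $K$ be a finitely generated subfield of $\prod_\omega\Bbbk$. Let $L<\GL_d(K)$ be generated by a tuple $S$ whose scale $\mu$ is not negligible. For $a\in\prod_\omega\Bbbk$ put
$$|a|_\mu=\lim_\omega|a_n|^{1/\mu_n}\in[0,\infty].$$
Where it is finite, this function is multiplicative and ultrametric. For $\Bbbk=\C$ this holds because $\lim_\omega2^{1/\mu_n}=1$. Thus
$$\OO(S)=\{a\in K:|a|_\mu<\infty\},\qquad\OO'(S)=\{a\in K:|a|_\mu\le1\}$$
are valuation rings of $K$, and $L<\GL_d(\OO(S))$. Some entry $a$ of a generator or of its inverse has $\log|a|_\mu=1$. Hence
\begin{equation}\label{strict}
\OO'(S)\subsetneq\OO(S).
\end{equation}

The maximal ideal of $\OO(S)$ is $\{|a|_\mu=0\}$. The residue field $\tilde K$ is countable, and $|\cdot|_\mu$ induces an ultrametric absolute value on it. Let $\Lambda=\log|\tilde K^\times|_\mu$, a countable subgroup of $\R$.

The group $L$ acts on $V=\tilde K^d$. For $\gamma\in\R^d$ put $N_\gamma(u)=\max_ie^{\gamma_i}|u_i|_\mu$. Let $\NN$ be the set of ultrametric norms on $V$ that are bounded above and below by positive multiples of $N_0$ (cf. \cite{GI}). It is a Borel subset of $\R^V$, on which $\GL_d(\tilde K)$ acts by $(gN)(u)=N(g^{-1}u)$. Let
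$$Q=\GL_d(\tilde K)\,N_0.$$
This is a countable set, and it contains $N_\gamma$ for all $\gamma\in\Lambda^d$. We will show that $\Omega\lto Q$.

\subsection{Random norms}

\begin{lemma}\label{step1}
$\Omega\lto\NN$.
\end{lemma}

\begin{proof}
For $x\in\Omega$, $t\in\R^d$ and $u\in\OO(S)^d$ put
$$N_{x,t}(u)=\max_i\,e^{t_i}\,|(\kappa(x)^{-1}u)_i|_\mu.$$
The entries of $\kappa(x)^{\pm1}$ satisfy $|\cdot|_\mu\le1$, so $N_{x,0}=N_0$. Hence $N_{x,t}$ descends to an element of $\NN$. It depends measurably on $(x,t)$.

Given a finite $E\subset L$, choose $c>0$ such that the entries of $g^{\pm1}$, for $g\in E$, satisfy $|\cdot|_\mu\le e^c$. The matrix $b=\kappa(gx)^{-1}g\kappa(x)$ is upper triangular, and the entries of $b^{\pm1}$ obey the same bound. Put $\alpha_i=\log|b_{ii}|_\mu\in[-c,c]$. We claim that
\begin{equation}\label{chamber}
gN_{x,t}=N_{gx,\,t-\alpha}\qquad\text{if } t_j-t_i>2c \text{ for all } i<j.
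\end{equation}
Let $u$ be non-zero in $V$, and let $w=\kappa(gx)^{-1}u$. The values of the two sides at $u$ are
$$\max_i\,e^{t_i}\Big|b_{ii}^{-1}w_i+\sum_{j>i}(b^{-1})_{ij}w_j\Big|_\mu
\qquad\text{and}\qquad \nu=\max_i\,e^{t_i}|b_{ii}^{-1}w_i|_\mu .$$
For $j>i$ we have $e^{t_i}|(b^{-1})_{ij}w_j|_\mu\le e^{t_i-t_j+2c}\nu<\nu$. The ultrametric inequality now gives \eqref{chamber}.

Take $M>c$, and let $\zeta(x)$ be the law of $N_{x,t}$ when $t$ is uniform in the cube $\prod_i[3iM,3iM+M]$. Every such $t$ satisfies the condition in \eqref{chamber}. Hence $\|g\zeta(x)-\zeta(gx)\|\le2dc/M$ for all $x$, and $M$ is arbitrary.
\end{proof}

\subsection{Orthogonal bases}

Non-zero vectors $u_1,\dots,u_r$ are {\it orthogonal} for $N$ if $N(\sum a_iu_i)=\max_i|a_i|_\mu N(u_i)$ for all scalars $a_i$. Let $\NN_r\subset\NN$ be the invariant Borel set of norms that have $r$ orthogonal vectors. Then $\NN_1=\NN$. In general $\NN_d\ne\NN$, because $\tilde K$ need not be spherically complete.

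\begin{lemma}\label{step2}
$\NN_r\lto\NN_{r+1}$ for $1\le r<d$.
\end{lemma}

\begin{proof}
For a subspace $W$ write $N(u,W)=\inf_{w\in W}N(u-w)$. This is an ultrametric seminorm in $u$. If $N(u,W)=N(u)$, then
$$N(au+w)=\max\{|a|_\mu N(u),N(w)\}\qquad(w\in W).$$
So if $u\neq 0$, it can be added to any orthogonal family in $W$.

Call $W$ {\it maximal} for $N$ if it is spanned by an orthogonal family of the largest possible size. Then
\begin{equation}\label{immediate}
N(u,W)<N(u)\qquad\text{for all } u\ne0.
\end{equation}
For such $W$ and $\tau>1$ define $N_{W,\tau}\in\NN$ by
$$N_{W,\tau}(u)=\max\{N(u),\ \tau N(u,W)\}.$$

{\it Claim 1. If $N\in\NN_r$, then $N_{W,\tau}\in\NN_{r+1}$.}

The two norms agree on $W$, so we may assume $W\ne V$. Take $u\notin W$. Linear forms on $V$ are bounded for $N_0$, and hence for $N$, so $N(u,W)>0$. After changing $u$ by an element of $W$ we have $N(u)\le\tau N(u,W)$. For all $w\in W$,
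$$N_{W,\tau}(u-w)\ge\tau N(u,W)=N_{W,\tau}(u).$$
So $u$ can be added to the orthogonal basis of $W$.

{\it Claim 2. If $W$ and $W'$ are maximal for $N$, then $N_{W,\tau}=N_{W',\tau}$ for all $\tau$ close enough to $1$.}

Apply \eqref{immediate} to the vectors of an orthogonal basis of $W'$. We obtain $\vartheta<1$ with $N(w',W)\le\vartheta N(w')$ for all $w'\in W'$. Let $u\ne0$. By \eqref{immediate}, in computing $N(u,W')$ we need only those $w'$ with $N(u-w')<N(u)$. These satisfy $N(w')=N(u)$. Therefore
$$N(u,W)\le\max\{N(u,W'),\ \vartheta N(u)\}.$$
So $N_{W,\tau}\le N_{W',\tau}$ when $\tau\vartheta\le1$. The claim follows by symmetry.

Now let $W(N)$ be the first maximal subspace for $N$, and put $\phi_j(N)=N_{W(N),\,1+1/j}$. By Claim 1 these are Borel maps $\NN_r\to\NN_{r+1}$. Both $gW(N)$ and $W(gN)$ are maximal for $gN$. So Claim 2 gives $\phi_j(gN)=g\phi_j(N)$ for large $j$, and Lemma \ref{tools}(2) applies.
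\end{proof}

\subsection{Rounding}

\begin{lemma}\label{step3}
$\NN_d\lto Q$.
\end{lemma}

\begin{proof}
Let $P$ be the Borel set of pairs $(N,\gamma)\in\NN\times\R^d$ with $N\in\GL_d(\tilde K)N_\gamma$. The group $L$ acts on the first coordinate. The countable amenable group $A=\Lambda^d\rtimes\mathrm{Sym}(d)$ acts on the second coordinate. Both preserve $P$.

The norm $N$ determines $\gamma$ up to $A$. Indeed, for $c\in\R$ the quotient $\{N\le e^c\}/\{N<e^c\}$ is a vector space over the residue field of $\tilde K$, and its dimension is the number of $i$ with $\gamma_i\in c+\Lambda$.

For $N\in\NN_d$ let $u_1,\dots,u_d$ be its first orthogonal basis, and put $\phi(N)=(N,(\log N(u_i))_i)\in P$. By the previous paragraph, $g\phi(N)\in A\phi(gN)$. Lemma \ref{tools}(3) gives $\NN_d\lto P$.

It remains to show $P\lto Q$. A matrix $c$ fixes $N_\gamma$ if and only if
\begin{equation}\label{ineq}
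\gamma_i-\gamma_l\le-\log|(c^{\pm1})_{il}|_\mu
\end{equation}
for all non-zero entries of $c$ and $c^{-1}$. The right sides lie in $\Lambda$.

A finite system of such inequalities that has a real solution also has a solution in $\Lambda^d$. To see this, regard each inequality as an arrow from $l$ to $i$, weighted by its right side. No cycle has negative weight. So we may take the $i$-th coordinate to be the least weight of a path ending at $i$, the empty path included.

Exhaust $\GL_d(\tilde K)$ by finite sets $C_1\subset C_2\subset\cdots$. For $\gamma\in\R^d$, let $\gamma^{(j)}$ be the first point of $\Lambda^d$ such that every element of $C_j$ fixing $N_\gamma$ also fixes $N_{\gamma^{(j)}}$. It exists by what we just showed, and it is a Borel function of $\gamma$ by \eqref{ineq}.

For $p=(N,\gamma)\in P$ let $\sigma(p)$ be the first matrix with $N=\sigma(p)N_\gamma$. Put
$$\phi_j(p)=\sigma(p)N_{\gamma^{(j)}}\in Q.$$
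For $g\in L$, the point $gp$ has the same second coordinate $\gamma$, and the matrix $\sigma(gp)^{-1}g\sigma(p)$ fixes $N_\gamma$. Once this matrix lies in $C_j$, it fixes $N_{\gamma^{(j)}}$, and then $\phi_j(gp)=g\phi_j(p)$. Lemma \ref{tools}(2) applies.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Let $K$ be the field generated by the entries of $L$. Consider all finite tuples that lie in a $\GL_d(K)$-conjugate of $L$. Suppose that one of them, $S$, generates a group that is not tame. By hypothesis its scale $\mu$ is not negligible.

Lemmas \ref{step1}, \ref{step2} and \ref{step3} give $\Omega\lto Q$ for the group $\langle S\rangle$. By Lemma \ref{stab}, some finitely generated subgroup of $\langle S\rangle$ fixes a point of $Q$ and is not tame. The map $\GL_d(\OO(S))\to\GL_d(\tilde K)$ is onto, and the stabilizer of $N_0$ in $\GL_d(\OO(S))$ is $\GL_d(\OO'(S))$. After conjugating, we obtain a tuple $S'$ in $\GL_d(\OO'(S))$ that is again of the kind considered, and generates a group that is not tame.

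Its scale $\mu'$ is not negligible, and $\lim_\omega\mu_n'/\mu_n=0$. Together with \eqref{strict} this gives
$$\OO(S')\subset\OO'(S)\subsetneq\OO(S).$$
Repeating, we get an infinite strictly decreasing chain of valuation rings of $K$. This is impossible. The rings between a valuation ring and $K$ correspond to its prime ideals, and its Krull dimension is at most one more than the transcendence degree of $K$ \cite[Chapter VI]{ZS}. Hence $L$ is tame. \qed

\section{Examples}\label{section.ex}

We prove Theorem \ref{main.hyp}. The following proposition takes the place of Proposition \ref{key}. It makes no properness assumption.

\subsection{Actions on hyperbolic spaces}

\begin{prop}\label{hyp}
Let $\Gamma_n$ act by isometries on $\delta$-hyperbolic geodesic spaces $X_n$, with $\delta$ fixed. Let $L<\prod_\omega\Gamma_n$ be finitely generated. Suppose that a finitely generated subgroup $H<L$ is tame whenever there are $p_n\in X_n$ with
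\begin{equation}\label{displ}
\lim_\omega d(p_n,g_np_n)<\infty\qquad\text{for all } g\in H.
\end{equation}
Then $L$ is tame. If the $X_n$ are trees, it is enough to consider those $H$ for which almost every $H_n$ fixes a point.
\end{prop}

\begin{proof}
Let $\Lambda$ be the ordered group $\prod_\omega\R$ modulo the bounded sequences. Let $T$ be $\prod_\omega X_n$ with points at bounded distance identified. Then $T$ is a $\Lambda$-tree \cite{Ch}, and its point stabilizers satisfy \eqref{displ}. For trees we take neither quotient, and the argument is the same.

Fix $o\in T$. By closing up countably many times, we find a countable subgroup $\Lambda_0<\Lambda$ and a countable $L$-invariant set $T_0\subset T$ containing $o$, with the following properties. The set $T_0$ is closed under medians and its distances lie in $\Lambda_0$. For $u,u'\in T_0$, it contains each point of $[u,u']$ whose distance from $u$ lies in $\Lambda_0$. By Lemma \ref{stab} it suffices to prove $\Omega\lto T_0$.

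Let $\beta:C\to\Lambda_0$ be a $1$-Lipschitz function on a non-empty convex subset of $T_0$. Say that $w$ is {\it below} $u$ if $\beta(u)-\beta(w)=d(u,w)$. Call $\beta$ a {\it height} if any two points of $C$ have a common point below them. The heights form a standard Borel $L$-space $Z$, on which $\Lambda_0$ acts by adding constants.

{\it Step 1: $\Omega\lto Z$.} Let $x\in\Omega$ and $y=xo$. For fixed $u,w\in T_0$, the condition $w\in[u,y]$ is measurable in $x$. Call $u,u'\in T_0$ equivalent if $[u,y]\cap[u',y]$ meets $T_0$. This is an equivalence relation with convex classes. There are at most two classes, because the median of $u_1,u_2,u_3$ lies on at least two of the segments $[u_i,y]$.

On a class $C$ with first point $u_C$, put $\beta_C(u)=d(u,y)-d(u_C,y)$. This equals $d(u,w)-d(u_C,w)$ for any $w\in T_0\cap[u,y]\cap[u_C,y]$. So it lies in $\Lambda_0$, and $\beta_C$ is a height. Let $\phi(x)\in Z\times Z$ list the heights of the classes in the order of their first points, with a repetition if there is only one class. Then $\phi$ is measurable, and $g\phi(x)\in A\phi(gx)$ for $A=\Lambda_0^2\rtimes\Z/2$. Lemma \ref{tools}(3) gives $\Omega\lto Z\times Z\lto Z$.

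{\it Step 2: $Z\lto T_0$.} Let $\beta:C\to\Lambda_0$ be a height. Let $u\in C$ and $t\in\beta(C)$ with $t\le\beta(u)$. There is exactly one point $u[t]$ of height $t$ below $u$. For existence, take $w$ below both $u$ and a point of height $t$, and go a distance $\beta(u)-t$ along $[u,w]$. For uniqueness, two such points have a common point $w$ below them, so both lie on $[u,w]$ at the same distance from $u$. It follows that $u[t]=u'[t]$ if some $w$ below $u$ and $u'$ has $\beta(w)\ge t$.

Let $t_j$ be the least of the first $j$ elements of $\beta(C)\subset\Lambda_0$, or of all of them if there are fewer. It does not change when $\beta$ is replaced by $g\beta$. For each $w\in C$ we have $t_j\le\beta(w)$ for large $j$. Put $\phi_j(\beta)=u_C[t_j]$ if $t_j\le\beta(u_C)$, and $\phi_j(\beta)=u_C$ otherwise. By the previous paragraph, any other starting point gives the same result for large $j$. Hence $\phi_j(g\beta)=g\phi_j(\beta)$ for large $j$, and Lemma \ref{tools}(2) applies.
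\end{proof}

\subsection{Relatively hyperbolic groups}

Let $\Gamma$ be hyperbolic relative to finitely generated, uniformly exact subgroups $P_1,\dots,P_r$, possibly with $r=0$. It is exact by \cite{A,Oz1}. It acts properly on a proper hyperbolic geodesic space $X$ and preserves a family of disjoint horoballs. The stabilizers of the horoballs are the conjugates of the $P_i$, and the action on their complement is cocompact \cite{Bo}.

By Proposition \ref{hyp}, it suffices to show that a group $H$ satisfying \eqref{displ} is tame. If $p_n$ stays at bounded distance from the complement of the horoballs, then the generators of $H_n$ are conjugate into a fixed finite set, and Lemma \ref{easy}(3) applies. Otherwise almost every $H_n$ preserves the horoball containing $p_n$. Then $H_n$ is conjugate into one fixed $P_i$ for almost every $n$, and Lemma \ref{criterion} applies. This proves Theorem \ref{main.hyp}(1).

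\subsection{Mapping class groups}

Let $\Gamma$ be a mapping class group. We may assume it is not virtually free. We use four facts.
\begin{enumerate}
\item $\Gamma$ is exact \cite{Ki,H}.
\item A normal subgroup $\Gamma'$ of finite index acts on hyperbolic geodesic spaces $Y_1,\dots,Y_r$ so that an orbit map to $Y=\prod Y_i$ is a quasi-isometric embedding \cite{BBF}.
\item $\Gamma$ acts on an injective metric space $I$, and the orbit maps are quasi-isometries \cite{HHP}.
\item Let $\Delta(I)$ be the set of functions $f:I\to\R$ with $f(z)+f(z')\ge d(z,z')$ for all $z,z'$. There is a map $\Delta(I)\to I$ that is $1$-Lipschitz for the supremum distance and commutes with isometries of $I$ \cite[Propositions 3.1 and 3.7]{La}.
\end{enumerate}

Fix $y_0\in Y$ and $z_0\in I$. By (2) and (3) there is $c$ with $d(\gamma z_0,\gamma'z_0)\le c\,d(\gamma y_0,\gamma'y_0)+2c$ for $\gamma,\gamma'\in\Gamma'$. For $y\in Y$, the function
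$$f_y(z)=\inf_{\gamma\in\Gamma'}\big(c\,d(y,\gamma y_0)+c+d(\gamma z_0,z)\big)$$
therefore lies in $\Delta(I)$. By (4) we obtain a $\Gamma'$-equivariant $c$-Lipschitz map $Y\to I$.

Let $L<\prod_\omega\Gamma$ be finitely generated. Apply Lemma \ref{stab} with $Q=\Gamma/\Gamma'$, and then Proposition \ref{hyp} to each $Y_i$ in turn. We are reduced to a group $H<\prod_\omega\Gamma'$ that satisfies \eqref{displ} at points of $Y$, and hence at points of $I$. By (3), the generators of $H_n$ are conjugate into a fixed finite set. So $H$ is tame by (1) and Lemma \ref{easy}(3). This proves Theorem \ref{main.hyp}(2).

\begin{question}
Is $\mathrm{Out}(F_n)$ uniformly exact?
\end{question}

\subsection{Three manifold groups}

Let $\Gamma_n=\pi_1(M_n)$, with $M_n$ closed and orientable. Apply the tree case of Proposition \ref{hyp} to the Bass--Serre trees of the prime decompositions, and then to those of the torus decompositions. By geometrization, we are reduced to the case where almost every $H_n$ lies in the fundamental group of a hyperbolic manifold, or almost every $H_n$ lies in that of a Seifert manifold.

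In the first case $H_n$ is discrete in $\mathrm{PSL}_2(\C)<\GL_3(\C)$. In the second case $H_n$ maps with cyclic kernel to a $2$-orbifold group, and every such group embeds discretely in $\GL_3(\R)$. So $H$ is tame by Theorem \ref{main}(2) and Lemma \ref{easy}(2). This proves Theorem \ref{main.hyp}(3).

\section{Continuity and well-orderedness}

\subsection{Continuity}

We use the standard localization argument for property A (cf. \cite[Chapter 5]{BO} and \cite{Oz3}).

\begin{proof}[Proof of Theorem \ref{cont}]
Let $f$ be supported on words of length at most $l$. For a marked group $(G,S)$, let $\|f\|_{G,R}$ be the norm of the restriction of $\lambda_G(f)$ to $\ell^2(B_R(S))$. It increases to $\|\lambda_G(f)\|$ with $R$. For fixed $R$ we have $\|f\|_{G_n,R}=\|f\|_{L,R}$ for large $n$. Hence $\liminf\|\lambda_{G_n}(f)\|\ge\|\lambda_L(f)\|$.

Suppose $(G,S)$ has an $(R,\epsilon)$-map $\zeta$. Define an isometry
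$$J:\ell^2(G)\to\ell^2(B_R(S))\otimes\ell^2(G),\qquad J\delta_x=\sqrt{\zeta(x)}\otimes\delta_x.$$
For a word $w$ of length at most $l$,
$$\big\|w\sqrt{\zeta(x)}-\sqrt{\zeta(wx)}\big\|_2^2\le\|w\zeta(x)-\zeta(wx)\|_1\le l\epsilon.$$
So $\|(\lambda_G\otimes\lambda_G)(w)J-J\lambda_G(w)\|\le\sqrt{l\epsilon}$. The unitary $\delta_g\otimes\delta_x\mapsto\delta_g\otimes\delta_{g^{-1}x}$ conjugates $\lambda_G\otimes\lambda_G$ to $\lambda_G\otimes1$, and it preserves $\ell^2(B_R(S))\otimes\ell^2(G)$. Therefore
$$\|\lambda_G(f)\|\le\|f\|_{G,R}+\sqrt{l\epsilon}\,\|f\|_1.$$
By uniform exactness, one $R$ serves for all $G_n$. Hence $\limsup\|\lambda_{G_n}(f)\|\le\|\lambda_L(f)\|+\sqrt{l\epsilon}\|f\|_1$ for every $\epsilon>0$.

By the coarea formula, $h(G,S)$ is the infimum of $\sum_i\|s_i\varphi-\varphi\|_1/\|\varphi\|_1$ over non-zero, finitely supported $\varphi\ge0$. Let $h_R(G,S)$ be the infimum over those supported in $B_R(S)$. Given $\varphi$ and $y\in G$, put $\varphi_y(g)=\varphi(gy)\,\zeta(gy)(g)$. These functions are supported in $B_R(S)$, and
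$$\sum_y\|\varphi_y\|_1=\|\varphi\|_1,\qquad
\sum_y\|s_i\varphi_y-\varphi_y\|_1\le\|s_i\varphi-\varphi\|_1+\epsilon\|\varphi\|_1.$$
So $h\le h_R\le h+k\epsilon$ for every $G_n$. Also $h_R(L,S)$ decreases to $h(L,S)$, and for fixed $R$ we have $h_R(G_n,S_n)=h_R(L,S)$ for large $n$. The convergence of $h$ follows.
\end{proof}

\subsection{Well-orderedness}

\begin{proof}[Proof of Theorem \ref{well}]
Passing to a marked quotient does not increase $1-\rho$, because return probabilities can only grow. It does not increase $h$, because we can push the functions $\varphi$ forward.

(1) Let $\psi$ be $1-\rho$ or $h$. Suppose that $\psi(G_n,S_n)$ is strictly decreasing. Pass to a subsequence converging to $(L,S)$. By Theorem \ref{cont}, $\psi(G_n,S_n)$ tends to $\psi(L,S)$, so it is always greater than $\psi(L,S)$. But by Lemma \ref{basic}, $(G_n,S_n)$ is a marked quotient of $(L,S)$ for large $n$. This is a contradiction.

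(2) Let $\MM$ be the closure of the set of members of $\MM_k(\CC)$ with $\rho\ge t$. It is compact, and $\rho\ge t$ on $\MM$ by Theorem \ref{cont}. Cover $\MM$ by the neighborhoods, given by Lemma \ref{basic}, of finitely many of its points. These points are the required marked groups.
\end{proof}

\section{Finiteness}

We use Kesten's theorem \cite{Ke}: if $N$ is a normal subgroup of $L$, then $\rho(L/N,S)=\rho(L,S)$ if and only if $N$ is amenable.

\begin{proof}[Proof of Theorem \ref{finite}]
Suppose there are infinitely many distinct such marked groups $(G_n,S_n)$. We may assume that they converge to $(L,S)$ and, by Lemma \ref{basic}, that $G_n=L/N_n$. Theorem \ref{cont} gives $\rho(L,S)=t$. By Kesten's theorem, each $N_n$ lies in the largest amenable normal subgroup $A$ of $L$.

The image of $A$ in $G_n$ is amenable and normal, so it has at most $c$ elements. Any finitely many distinct elements of $L$ remain distinct in $G_n$ for large $n$. Hence $|A|\le c$, and $A$ embeds in $G_n$ for large $n$. Thus $N_n=1$ and $(G_n,S_n)=(L,S)$ for large $n$, a contradiction.
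\end{proof}

\end{document}
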